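# Perturbed-Restart (PR) Optimization for Exact Ground States of Complex QUBO Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heuristics for Quadratic Unconstrained Boolean Optimization (QUBO) are judged by how close they come to the ground-state energy and by how often they reach it. The recent Cluster-based Message-Passing (CluMP) algorithm improves both figures on sparse Gaussian spin glasses, but has no guarantee of reaching the ground state. A small residual energy does not provide one, since a solver can be nearly optimal in every run and optimal in none.

We show that this obstacle disappears when the solver is restarted on slightly perturbed couplings. Take a connected graph of bounded mean connectivity with $N$ spins and Gaussian couplings, and any solver with relative residual energy $\varepsilon$. On all but an exponentially small fraction of samples, one perturbed restart returns the exact ground state with probability at least $\exp[-O(\varepsilon^{1/6}\ln(1/\varepsilon))N]$. The same holds for every low-lying state, with no restriction on frustration. Combined with a message-passing solver, the method finds ground states on random regular graphs of connectivity $C$ in time $\exp[O(NC^{-1/24}\ln C)]$ and polynomial memory. This is subexponential whenever $C$ diverges, however slowly. The results are analytical and asymptotic.

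---

***Introduction.*** Finding the ground state (GS) of a frustrated Ising model is a standard form of the QUBO problem and is NP-hard in general [1]. Simulated Annealing (SA) [2] and Extremal Optimization [3] search by single-spin moves, while the cluster-exact approximation [4] optimizes unfrustrated clusters. The CluMP algorithm of Rissone *et al.* [5] uses Belief Propagation to update frustrated clusters as well. On lattice regular graphs (LRGs) and random regular graphs (RRGs) with about $10^3$ spins, its two variants leave a mean energy gap of 0.3–0.4% and reach the best known energy in 7–16% of the runs. This evidence is numerical, and the advantage shrinks as the connectivity $C$ grows.

Rigorous results on message passing control only the energy gap. Incremental algorithms approach the GS energy of the Sherrington–Kirkpatrick (SK) model [6–8] and the maximum cut of RRGs of large degree [9]. To deduce exact optimality from such a bound, one would need the residual energy to fall below the first excitation, which is far beyond the proven accuracy [8].

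Exact algorithms, in turn, have large exponents. Branching methods take time $2^{[1-\Omega(\ln C/C)]N}$ [10], recently improved to $2^{(1-c)N}$, with a small constant $c$, for unit-weight semirandom instances and expanders [11]. Fast matrix multiplication gives $2^{\omega N/3}\ge 2^{2N/3}$ with exponential memory [12]. Two preprints discussed in Ref. [11] claim subexponential algorithms for $k$-SAT. According to that reference, they improve on exhaustive search for these problems only when $C=O(\sqrt{\ln N})$.

Here we prove that a small energy gap can be converted into a guaranteed success rate, for any solver and on any connected sparse graph. The conversion requires only that each run use a slightly perturbed copy of the couplings. We then obtain a GS algorithm for RRGs whose time exponent per spin vanishes as a power of $C$. To our knowledge, both statements are new.

Perturbing the input is an old heuristic [13], and Chatterjee used it to construct distant near-ground states [14]. The closest precedent is the lattice sieve of Ajtai, Kumar, and Sivakumar [15], where a perturbation forces an approximate procedure to reveal a shortest vector. Our mechanism is different. After a gauge transformation [16], the couplings seen from a low-energy state are described by a log-concave measure. Concentration of this measure makes the GS nearly as accessible as the states that the solver usually finds.

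***The PR Algorithm.*** Consider a connected graph $\mathcal G(V,E)$ with $N\ge2$ nodes and $M$ edges. The couplings $J_{ij}$ are independent standard Gaussians, as in the main benchmarks of Ref. [5], and

$$\mathcal H_J(\sigma)=-\sum_{\langle ij\rangle}J_{ij}\sigma_i\sigma_j,\qquad \sigma_i=\pm1. \tag{1}$$

We identify $\sigma$ with $-\sigma$, so the GS is almost surely unique. A configuration is *$\varepsilon$-optimal* if

$$\mathcal H_J(\sigma)-\min_\tau \mathcal H_J(\tau)\le\Delta\equiv\varepsilon\sqrt{NM}. \tag{2}$$

The mean GS energy has modulus at most $1.2\sqrt{NM}$, so $\varepsilon$ plays the role of the normalized gap of Ref. [5].

A *solver* $\mathcal A$ is any procedure, possibly randomized, that maps couplings to a configuration. A complete run of CluMP, R-CluMP, or SA is an example. Write $(J^\eta)_{ij}=J_{ij}\eta_i\eta_j$. One PR trial of strength $\delta$ has three steps:

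1. Draw a standard Gaussian vector $g$ and set $J'=\sqrt{1-\delta^2}\,J+\delta g$.
2. Draw a uniformly random configuration $\eta$ and compute $\tau=\mathcal A(J'^{\,\eta})$.
3. Return $\sigma_i=\eta_i\tau_i$.

The algorithm performs $R$ independent trials and keeps the output with the lowest energy under the original couplings.

The topology enters through one number. If $\mathcal G$ contains $\kappa$ edge-disjoint spanning trees, we set

$$\rho=\frac{M}{\kappa(N-1)}\ge1. \tag{3}$$

Taking $\kappa=1$ shows that $\rho$ is bounded whenever the mean connectivity is, however heterogeneous the graph. A graph whose cuts all have at least $c$ edges admits $\kappa=\lfloor c/2\rfloor$ [17]. Hence $\rho=N/(N-1)$ for periodic LRGs and for typical RRGs of even connectivity.

***Results.*** Our main result bounds the success rate of one trial on a fixed sample.

**Theorem 1.** *Let $0<\delta\le1/13$ and $\varepsilon=\delta^6$. Suppose that $\mathcal A(J)$ is $\varepsilon$-optimal with probability at least $e^{-\varepsilon N}$, over $J$ and the randomness of $\mathcal A$. Then, with probability at least $1-e^{-8\delta^3N}$ over $J$, every $\varepsilon$-optimal configuration $\sigma$, including the GS, satisfies*

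$$\mathbb P(\text{one trial returns }\sigma\mid J)\ \ge\ \exp\!\big[-32\rho\,\delta\ln(1/\delta)\,N\big]. \tag{4}$$

The proof is in the End Matter. It assumes nothing about convergence, stability, or detailed balance of the solver. The solver may even fail on all but an exponentially small fraction of samples.

With

$$R=\big\lceil 2N\exp[32\rho\,\delta\ln(1/\delta)N]\big\rceil \tag{5}$$

trials, the probability of missing some $\varepsilon$-optimal state on a sample obeying Eq. (4) is at most $2^Ne^{-2N}\le e^{-N}$. PR therefore lists the whole spectrum up to excitation energy $\Delta$. The list also gives a Gibbs sampler at inverse temperatures $\beta\ge N/\Delta$, where the omitted states have total weight at most $(2/e)^N$.

Two consequences follow for graph families with bounded $\rho$.

*(i) Exact and nearly exact optimization have the same time exponent.* Suppose that every fixed accuracy $\varepsilon$ is reached with probability at least $1/2$ in time $e^{aN}$, for large $N$. Taking $\delta$ small in Eq. (5), the GS is found with high probability in time $e^{a'N}$ for every $a'>a$. In particular, a polynomial-time heuristic whose residual energy vanishes as $N\to\infty$ yields a subexponential GS algorithm.

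*(ii) Logarithmic relaxation is enough for stretched-exponential time.* Annealing is expected to leave a residual energy $\varepsilon\sim(\ln t)^{-\zeta}$ after $t$ sweeps [18]. Suppose that a solver achieves $\varepsilon=O((\ln t)^{-\zeta})$, for some $0<\zeta\le1$, with probability at least $1/2$ at $\ln t=N^{6/(6+\zeta)}$. Theorem 1 then applies with $\delta\propto N^{-\zeta/(6+\zeta)}$, and the GS is found in time $\exp[O(N^{6/(6+\zeta)}\ln N)]$.

At large connectivity we can verify the hypothesis of Theorem 1. Appendix A adapts incremental message passing [6–9] to sparse Gaussian couplings. It uses the recent theorem that the zero-temperature SK order parameter has full support [19]. As in Refs. [6–8], real arithmetic, Gaussian draws, and access to sample-independent Parisi data have unit cost.

**Theorem 2.** *Let $\mathcal G$ be $C$-regular, with all nontrivial adjacency eigenvalues of modulus at most $\lambda$. Suppose that*

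$$\varepsilon\equiv16\,C^{-1/4}+2\lambda/C\le13^{-6}.$$

*Then PR with the solver of Appendix A finds the GS with probability at least $1-e^{-8\sqrt\varepsilon N}-e^{-N}$. It uses polynomial memory and time $\mathrm{poly}(N)\exp[11\,\varepsilon^{1/6}\ln(1/\varepsilon)N]$.*

RRGs with $3\le C\le N/2$ have $\lambda=O(\sqrt C)$ with high probability [20]. Using exhaustive search when $C$ is below a constant, the GS is therefore found with high probability in time

$$\exp\!\big[O\big(N\,C^{-1/24}\ln C\big)\big], \tag{6}$$

with an absolute implied constant. Equation (6) is subexponential for every diverging $C$, including the range $C\gg\sqrt{\ln N}$ that the claimed $k$-SAT algorithms do not reach. Table I summarizes the comparison.

| Method | Guarantee | Time |
|---|---|---|
| CluMP, R-CluMP [5] | none (numerical evidence) | chosen by the user |
| Message passing [9] | small energy gap at large $C$ | nearly linear |
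| Branching [10, 11] | certified GS | $2^{[1-\Omega(\ln C/C)]N}$, $2^{(1-c)N}$ |
| Matrix multiplication [12] | certified GS | $2^{\omega N/3}$ |
| **PR** | GS with high probability | $\exp[O(NC^{-1/24}\ln C)]$ |

TABLE I. **Guarantees on RRGs.** Each earlier bound refers to the class of couplings treated in the cited work.

***Discussion and Conclusions.*** Reference [5] measures the energy gap and the success rate separately. We have shown that, under perturbed restarts, the first controls the second. This holds for CluMP and for any other solver, on all the graph families considered there. On RRGs, the provable cost per spin of finding the GS tends to zero at large connectivity, which is where cluster moves lose their advantage.

The results have limits. The constants are poor: Eq. (4) beats random guessing only for $\varepsilon\lesssim10^{-15}$. We have run no simulations and claim no speedup on the $N\sim10^3$ benchmarks. At $C=4$ or $10$, Theorem 1 applies, but we do not prove that the residual energy of CluMP vanishes. If the claimed $k$-SAT algorithms are confirmed, they would supersede Eq. (6) at fixed $C$. Finally, PR does not certify its output, and the proof does not cover $\pm1$ couplings.

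Appendix B shows that the power $1/6$ in Theorem 1 cannot be raised above $1/2$. Finding its optimal value, and testing whether perturbed restarts help CluMP at practical sizes, are natural next steps.

---

## End Matter

### Gauge Fixing and Gaussian Inequalities

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^E$, and let $\mathbf 1$ denote an all-ones vector. There are $e^n$ configurations, where $n=(N-1)\ln2$ and $\sqrt{2n}\le1.2\sqrt N$. Define

$$F(K)=\max_\tau\sum_{\langle ij\rangle}K_{ij}\tau_i\tau_j,\qquad D(K)=F(K)-K\cdot\mathbf 1\ge0.$$

The excitation energy of $\sigma$ in the sample $J$ is $D(J^\sigma)$, and $J^\sigma$ has law $\gamma$ for each fixed $\sigma$. Both $F$ and $D$ are convex. The function $F$ is gauge invariant and $\sqrt M$-Lipschitz. As a maximum of $e^n$ centered Gaussians of variance $M$, it satisfies $\mathbb E_\gamma F\le\sqrt{2nM}\le1.2\sqrt{NM}$.

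We use a standard concentration result [21]. Let $d\mu\propto e^{-W}d\gamma$ be a probability measure with $W$ convex, and let $f$ be $L$-Lipschitz. Then $\mathbb E_\mu e^{\theta(f-\mathbb E_\mu f)}\le e^{\theta^2L^2/2}$ for all real $\theta$. Markov's inequality and the Gibbs variational principle give, for $x\ge0$ and any probability measure $\nu$,

$$\mu(f>\mathbb E_\mu f+x)\le e^{-x^2/2L^2}, \tag{7}$$

$$\frac{d\nu}{d\mu}\le e^{\Lambda}\quad\Longrightarrow\quad|\mathbb E_\nu f-\mathbb E_\mu f|\le L\sqrt{2\Lambda}. \tag{8}$$

We also need the Gaussian case of Wang's Harnack inequality [22].

**Lemma 1.** *Let $0\le f\le1$ with $\mathbb E_\gamma f>0$, and let $g\sim\gamma$. Then $\psi(v)=\sqrt{-2\ln\mathbb Ef(g+v)}$ is 1-Lipschitz.*

*Proof.* By translation, it suffices to show $\psi(v)\ge\psi(0)-|v|$ when $0<|v|<\psi(0)$. For $\theta>0$, Hölder's inequality and $f^{1+\theta}\le f$ give

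$$\mathbb Ef(g+v)=\mathbb E\big[f(g)e^{v\cdot g-|v|^2/2}\big]\le(\mathbb Ef(g))^{1/(1+\theta)}\,e^{|v|^2/2\theta}.$$

At $\theta=|v|/(\psi(0)-|v|)$, the right side equals $e^{-(\psi(0)-|v|)^2/2}$. ∎

### Density of Low-Energy States

The mean partition function, with energies measured from the GS, is

$$Z(\beta)=\mathbb E\sum_\sigma e^{-\beta D(J^\sigma)}=e^n\,\mathbb E_\gamma e^{-\beta D}.$$

**Lemma 2.** *If $\beta=b\sqrt{N/M}$ with $b\ge13$, then $\ln Z(\beta)\le\rho N\,(\ln b)/b$.*

*Proof.* Let $\tau(K)$ be the GS of the couplings $K$, and let $|\partial\tau|$ count the edges with $\tau_i\ne\tau_j$. Fix $h>0$ and put $\tau=\tau(K+h\mathbf 1)$. Optimality gives $\sum_{\langle ij\rangle}(K_{ij}+h)(\tau_i\tau_j-1)\ge0$, so $D(K)\ge2h|\partial\tau|$. Thus

$$e^{-\beta D(K)}\le f(K+h\mathbf 1),\qquad f(K)\equiv e^{-2\beta h|\partial\tau(K)|}.$$

By gauge symmetry, $\tau(K)$ is uniform under $\gamma$. Hence $\mathbb E_\gamma f=e^{-n}A$, where $A=\sum_\tau e^{-2\beta h|\partial\tau|}\ge1$.

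Apply Lemma 1 with $v=h\mathbf 1$. It gives $\psi(v)^2\ge\psi(0)^2-2\psi(0)|v|$, and here $\psi(0)^2=2(n-\ln A)\le2n$. Therefore

$$\ln Z(\beta)\le\ln A+h\sqrt{2nM}.$$

To bound $A$, keep only the edges of the $\kappa$ disjoint spanning trees $\mathcal T_l$ and use Hölder's inequality:

$$A\le\prod_{l=1}^\kappa\Big(\sum_\tau e^{-2\beta h\kappa|\partial\tau\cap\mathcal T_l|}\Big)^{1/\kappa}=\big(1+e^{-2\beta h\kappa}\big)^{N-1}.$$

Choose $h=\frac{\rho\ln b}{2b}\sqrt{N/M}$. Then $2\beta h\kappa\ge\ln b$, and $\ln Z(\beta)\le(1+0.6\rho\ln b)N/b$. The claim follows because $0.4\ln13>1$. ∎

### Reproducibility of the Solver's Output

Assume the hypotheses of Theorem 1, and set

$$X=\rho\,\delta\ln(1/\delta)\,N\ge2.56\,\delta N.$$

Define

$$p(K)=\mathbb P\big(\mathcal A(K^\eta)=\eta\big)\,\mathbb 1\{D(K)\le\Delta\},$$

where the probability is over the uniform gauge $\eta$ and the solver. The substitution $\eta\to\eta\sigma$ shows that $p(J^\sigma)$ is the probability that steps 2 and 3, applied to $J$, return $\sigma$ and that $\sigma$ is $\varepsilon$-optimal for $J$. Consequently

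$$\sum_\sigma p(J^\sigma)\le1,\qquad\alpha\equiv e^n\,\mathbb E_\gamma p\ge e^{-\varepsilon N}.$$

The probability measure $d\nu=\alpha^{-1}e^np\,d\gamma$ describes the couplings seen from a successful output.

Let $r=(1-\delta^2)^{1/4}$, so that $1-r\le\delta^2/2$. The operator $Uf(K)=\mathbb Ef(rK+\sqrt{1-r^2}\,g)$ is self-adjoint with respect to $\gamma$. Put

$$q(K)=U^2p(K)=\mathbb E\,p\big(\sqrt{1-\delta^2}\,K+\delta g\big)>0.$$

Since the law of $g$ is gauge invariant, a PR trial on $J$ returns $\sigma$ with probability at least $q(J^\sigma)$. We first show that $q$ is not too small on the solver's own outputs.

**Lemma 3.** $\mathbb E_\nu[-\ln q]\le1.4X$.

*Proof.* Let $K\sim\nu$ and $Y=rK+\sqrt{1-r^2}\,g$. Then

$$\mathbb E[D(Y)\mid K]=G(K)+rD(K),\qquad G\equiv UF-rF.$$

The function $G$ is gauge invariant and $2\sqrt M$-Lipschitz, and $\mathbb E_\gamma G=(1-r)\mathbb E_\gamma F\le0.6\,\delta^2\sqrt{NM}$. Gauge invariance gives $\mathbb E_\nu G=\mathbb E_\gamma[wG]$, where

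$$w(K)=\alpha^{-1}\sum_\sigma p(K^\sigma)\le e^{\varepsilon N}$$

is a probability density. Applying Eq. (8) with $\mu=\gamma$, and using $D(K)\le\Delta$, we get

$$\mathbb ED(Y)\le\big(0.6\,\delta^2+2\sqrt2\,\delta^3+\delta^6\big)\sqrt{NM}\le\delta^2\sqrt{NM}.$$

By self-adjointness, $Y$ has density $\alpha^{-1}e^nUp$ with respect to $\gamma$. Also $q(K)=\mathbb E[Up(Y)\mid K]$. Two applications of Jensen's inequality give

$$\begin{aligned}
\mathbb E_\nu[-\ln q]&\le\mathbb E[-\ln Up(Y)]
=\beta\,\mathbb ED(Y)+\mathbb E\ln\frac{e^{-\beta D(Y)}}{Up(Y)}\\
&\le\beta\,\mathbb ED(Y)+\ln\frac{Z(\beta)}{\alpha}.
\end{aligned}$$

Take $\beta=\delta^{-1}\sqrt{N/M}$. By Lemma 2, the right side is at most $\delta N+X+\delta^6N\le1.4X$. ∎

### From Typical Outputs to the Ground State

*Proof of Theorem 1.* Let $u=\sqrt{-2\ln q}$. Lemma 1, applied to $f(x)=p(\delta x)$, shows that $u$ is $\delta^{-1}$-Lipschitz. Lemma 3 gives $\mathbb E_\nu u\le\sqrt{2.8X}$.

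Now take $\beta=\delta^{-3}\sqrt{N/M}$ and introduce the probability measure

$$d\mu=\frac{e^n}{Z(\beta)}\,e^{-\beta D}\,d\gamma.$$

Because $D$ is convex, $\mu$ obeys Eqs. (7) and (8). By Lemma 2,

$$\ln Z(\beta)+\beta\Delta+\varepsilon N\le3\delta^2X+\delta^3N+\delta^6N\le\Lambda\equiv3.4\,\delta^2X.$$

Since $p\le1$, and $p$ vanishes where $D>\Delta$,

$$\frac{d\nu}{d\mu}=\frac{Z(\beta)\,p\,e^{\beta D}}{\alpha}\le e^\Lambda.$$

Equation (8) therefore yields

$$\mathbb E_\mu u\le\sqrt{2.8X}+\sqrt{6.8X}<4.3\sqrt X.$$

By Eq. (7), $\mu(u>8\sqrt X)\le\exp(-3.7^2\,\delta^2X/2)\le e^{-2\Lambda}$.

Call a sample bad if some $\varepsilon$-optimal $\sigma$ has $u(J^\sigma)>8\sqrt X$. A union bound over the configurations gives

$$\begin{aligned}
\mathbb P(J\text{ is bad})&\le e^n\,\gamma\big(D\le\Delta,\ u>8\sqrt X\big)\\
&\le Z(\beta)\,e^{\beta\Delta}\,\mu\big(u>8\sqrt X\big)\le e^{-\Lambda}\le e^{-8\delta^3N}.
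\end{aligned}$$

On every other sample, each $\varepsilon$-optimal $\sigma$ has $q(J^\sigma)\ge e^{-32X}$. This is Eq. (4). ∎

---

## Supplemental Material

### APPENDIX A: A Message-Passing Solver on Regular Graphs

We prove Theorem 2 by constructing a solver that satisfies the hypothesis of Theorem 1.

**Results used.** Let $S_N(\sigma)=N^{-1/2}\sum_{i<j}g_{ij}\sigma_i\sigma_j$ with standard Gaussian $g_{ij}$, and let $P_*=\lim N^{-1}\mathbb E\max S_N\approx0.763$.

(a) For every $N$, $\mathbb E\max S_N\le P_*N$ [23].

(b) There is a martingale $(m_t)_{0\le t\le1}$, in the filtration of a standard Brownian motion $B$, such that

$$m_0=0,\qquad|m_t|\le1,\qquad\mathbb Em_t^2=t,\qquad\mathbb E[m_1B_1]=P_*. \tag{A1}$$

In particular, $m_1=\pm1$. The martingale is the spatial derivative of the zero-temperature Parisi solution, evaluated along the Parisi diffusion. Reference [7] derives these identities when the order parameter is strictly increasing, and Ref. [19] proves that condition. They are collected in this form in Ref. [8].

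Our unit-cost data include a draw of the Parisi diffusion across one time interval, given its starting point and the Brownian increment. This is a scalar operation whose law does not depend on the sample.

**The solver.** We use the incremental scheme of Refs. [6, 7, 9]. The idea of making its fields exactly Gaussian by adding auxiliary noise comes from Refs. [8, 24].

There are $T=\lceil C^{1/4}\rceil$ rounds. Each node $i$ builds a Brownian path $B_i$ and the associated martingale $m_i$. Their normalized increments are

$$\xi_i^k=\sqrt T\,\big[B_i(\tfrac kT)-B_i(\tfrac{k-1}T)\big],\qquad x_i^k=\sqrt T\,\big[m_i(\tfrac kT)-m_i(\tfrac{k-1}T)\big],$$

with $x_i^0=0$. Order the steps $s=(k,i)$ by round and then by node. The working vector lies in $\mathbb R^E\oplus\mathbb R^{NT}$ and starts at $y_1=(J,g)$, with $g$ standard Gaussian. Let $e_s$ be the standard basis of the second summand. Step $s=(k,i)$ proceeds as follows:

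1. Define $a_s\in\mathbb R^E$ by $(a_s)_{ij}=x_j^{k-1}/\sqrt C$ for $j\in\partial i$, and zero on the other edges.
2. Set $\hat a_s=a_s/\max(1,|a_s|)$ and form the unit vector $v_s=\hat a_s+\sqrt{1-|\hat a_s|^2}\,e_s$.
3. Read $\xi_s\equiv\xi_i^k=v_s\cdot y_s$. Set $y_{s+1}=\Pi_sy_s+z_sv_s$, where $\Pi_s=I-v_sv_s^{\mathsf T}$ and $z_s$ is a fresh standard Gaussian.
4. Extend $B_i$ by the increment $\xi_s/\sqrt T$ and an independent Brownian bridge, and compute $x_i^k$.

The output is $\sigma_i=m_i(1)$. One run costs $O(NCT)$ operations.

**Independence of the paths.** Let $\mathcal F_s$ be generated by the increments and bridges up to step $s$. The vector $v_s$ is $\mathcal F_{s-1}$-measurable, and the map $(y_s,z_s)\mapsto(y_{s+1},\xi_s)$ is orthogonal. By induction, $(y_{s+1},\xi_s)$ is standard Gaussian and independent of $\mathcal F_{s-1}$. The $B_i$ are therefore independent Brownian motions, whatever loops the graph contains. The final working vector is independent of all of them.

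Iterating $y_s=\Pi_sy_{s+1}+\xi_sv_s$ gives

$$\mathbb E[y_1\mid\text{all paths}]=\sum_sw_s\xi_s,\qquad w_s=Q_{s-1}v_s,\qquad Q_s=\Pi_1\cdots\Pi_s, \tag{A2}$$

with $Q_0=I$.

**Comparison of $w_s$ with $a_s$.** Two telescoping sums give

$$v_s-w_s=\sum_{s'<s}(v_{s'}\cdot v_s)\,w_{s'},\qquad\sum_sw_sw_s^{\mathsf T}=I-Q_{NT}Q_{NT}^{\mathsf T}\preceq I.$$

The second says that the matrix with columns $w_s$ has norm at most one. Since $|v_{s'}\cdot v_s|\le|a_{s'}\cdot a_s|$ for $s'\ne s$,

$$\sum_s|v_s-w_s|^2\le\sum_{s'<s}(a_{s'}\cdot a_s)^2.$$

By Eq. (A1), the increments $x^1,\dots,x^T$ of one node are centered and orthonormal. Write $d_k=x^k/\sqrt T$. Then $|d_k|\le2$ and $\sum_k\mathbb Ed_k^2=1$. The conditional mean of $\sum_{l>k}d_l^2$, given the path up to time $k/T$, is at most one. Expanding the square gives

$$\mathbb E\Big(\sum_k(x^k)^2\Big)^2\le(4+2)\,T^2=6T^2.$$

Only two kinds of pairs have $a_{s'}\cdot a_s\ne0$:

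- Two steps at the same node $i$ give $C^{-1}\sum_{j\in\partial i}x_j^kx_j^l$ with $k\ne l$. The terms are independent and centered, so the second moment is $\mathbb E(x^kx^l)^2/C$.
- Two steps at adjacent nodes give $x_j^kx_i^l/C$, with second moment at most $C^{-2}$.

Summing over the pairs, with $M=NC/2$,

$$\sum_s\mathbb E|v_s-w_s|^2\le\frac{3NT^2}{C}+\frac{MT^2}{C^2}=\frac{3.5\,NT^2}{C}. \tag{A3}$$

In the first round, $a_s=\hat a_s=0$. In later rounds, $|a_s|^2$ is an average of $C$ independent variables of mean one, and $|a_s-\hat a_s|\le\frac12\big||a_s|^2-1\big|$. Hence

$$\sum_s\mathbb E|a_s-\hat a_s|^2\le\frac N{4C}\sum_k\mathbb E(x^k)^4\le\frac{1.5\,NT^2}{C}. \tag{A4}$$

**Energy of the output.** Let $\chi$ have entries $\sigma_i\sigma_j$ on the edges and zero on the auxiliary coordinates. It is a function of the paths, $|\chi|=\sqrt M$, and $\chi\cdot v_s=\chi\cdot\hat a_s$. By Eq. (A2),

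$$-\mathbb E\mathcal H_J(\sigma)=\mathbb E\Big[\chi\cdot\sum_sa_s\xi_s\Big]+\mathbb E\Big[\chi\cdot\sum_s(w_s-v_s+\hat a_s-a_s)\,\xi_s\Big].$$

The coefficients in the second sum are $\mathcal F_{s-1}$-measurable, so its terms are orthogonal. By Cauchy–Schwarz and Eqs. (A3) and (A4), the second expectation has modulus at most

$$\sqrt M\,\big(\sqrt{3.5}+\sqrt{1.5}\big)\,T\sqrt{N/C}\le2.2\,NT.$$

For the first expectation, use the independence of the paths and $\mathbb E[m_1x^k]=T^{-1/2}$ for $k\ge1$. It equals

$$N\sqrt C\sum_{k=2}^T\mathbb E[m_1\xi^k]\,\mathbb E[m_1x^{k-1}]=N\sqrt C\;\mathbb E\big[m_1(B_1-B_{1/T})\big].$$

Since $\mathbb E[m_1B_{1/T}]=\mathbb E[m_{1/T}B_{1/T}]\le1/T$, and $C^{1/4}\le T\le2C^{1/4}$, we obtain

$$-\mathbb E\mathcal H_J(\sigma)\ge N\sqrt C\,\big(P_*-5.4\,C^{-1/4}\big). \tag{A5}$$

**Energy of the ground state.** The nonzero Laplacian eigenvalues lie in $[C-\lambda,C+\lambda]$. The number of edges leaving a set $\Omega$ of nodes therefore satisfies

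$$(C-\lambda)\frac{|\Omega|\,|\Omega^c|}{N}\le|\partial\Omega|\le(C+\lambda)\frac{|\Omega|\,|\Omega^c|}{N}. \tag{A6}$$

If two configurations differ on $\Omega$, their energy difference has variance $4|\partial\Omega|$. The corresponding variance for $S_N$ is $4|\Omega||\Omega^c|/N$. The Sudakov–Fernique inequality states that, for centered Gaussian processes, larger increment variances give a larger expected maximum. With (a), it yields

$$\mathbb EF(J)\le P_*N\sqrt{C+\lambda}\le N\sqrt C\,\Big(P_*+\frac\lambda{2C}\Big). \tag{A7}$$

*Proof of Theorem 2.* Subtract Eq. (A5) from Eq. (A7) and use $N\sqrt C=\sqrt{2NM}$. The mean excitation energy of the output is at most

$$\big(8\,C^{-1/4}+\lambda/C\big)\sqrt{NM}=\Delta/2.$$

By Markov's inequality, the output is $\varepsilon$-optimal with probability at least $1/2$. This exceeds $e^{-\varepsilon N}$, because $\varepsilon N\ge16N^{3/4}$.

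By Eq. (A6), every cut has at least $C-\lambda-1$ edges. Since $\varepsilon\le13^{-6}$, Ref. [17] gives $\kappa\ge C/3$, and so $\rho\le2$. Theorem 1 with $\delta=\varepsilon^{1/6}$ and the number of trials in Eq. (5) now give the stated time and success probability. Only the current run and the best configuration need to be stored. ∎

### APPENDIX B: A Limit on the Exponent

Let $\mathcal G$ be a tree, so that $\rho=1$ and the GS satisfies every bond. Consider the solver that violates exactly the bonds with $|J_{ij}|<\sqrt\varepsilon$. Its mean excitation energy is

$$2M\,\mathbb E\big[|J_{ij}|\,\mathbb 1\{|J_{ij}|<\sqrt\varepsilon\}\big]\le0.8\,\varepsilon M.$$

It is thus $\varepsilon$-optimal with probability at least $1/5$, and it meets the hypothesis of Theorem 1 for large $N$. Without the perturbation, it never returns the GS of a sample containing a weak bond. Step 1 of the PR trial is therefore necessary.

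Now take any strength $\delta\in[0,1]$. Given $J'_{ij}$, the original coupling has the same sign with probability at least $1/2$. Each bond of the output is therefore wrong with probability at least

$$\tfrac12\,\mathbb P\big(|J'_{ij}|<\sqrt\varepsilon\big)\ge\sqrt\varepsilon/5,$$

independently of the others. The disorder-averaged success rate is at most $\exp[-\sqrt\varepsilon\,(N-1)/5]$. No choice of $\delta$ can replace $\varepsilon^{1/6}$ in Theorem 1 by $\varepsilon^a$ with $a>1/2$.
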